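\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\eps}{\epsilon}
\newcommand{\scalar}[1]{\langle #1 \rangle}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title{Beyond Sullivan's Range:\\ The Quadruple Bubble Theorem on $\R^2$ and $\S^2$}
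\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Standard bubbles are now known to be the unique least-perimeter clusters with $q \leq n+2$ cells on $\R^n$ and $\S^n$. For larger $q$ there are no standard bubbles. We solve the first such case, $n=2$ and $q=5$, for all volumes. The unique shortest way to enclose four given areas in the plane, or to divide the sphere into five given areas, is to inflate the two vertices of a standard double-bubble into triangles, which carry the two smallest areas. This completes the solution of the quadruple-bubble problem on $\R^n$ and $\S^n$ for all $n \geq 2$. In every dimension, we show that the analogous configuration uniquely minimizes perimeter among clusters with $n+3$ cells in which some two cells do not share an interface.
\end{abstract}

\section{Introduction}

Let $M^n$, $n \geq 2$, be Euclidean space $\R^n$ or the unit sphere $\S^n$, with curvature $K \in \{0,1\}$ and (unnormalized) volume $V$. A \emph{$q$-cluster} $\Omega = (\Omega_1,\ldots,\Omega_q)$ is a partition of $M^n$, up to null sets, into sets of finite perimeter called cells. The cells may be disconnected. On $\R^n$ all of them except $\Omega_q$ have finite volume. We write $\V$ for the set of possible volume vectors $V(\Omega)$, and $\interior \V$ for those with positive entries. The interfaces and the total perimeter are:
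\[
\Sigma_{ij} := \partial^* \Omega_i \cap \partial^* \Omega_j ~,~ A_{ij} := \H^{n-1}(\Sigma_{ij}) ~,~ P(\Omega) := \sum_{i<j} A_{ij} = \frac12 \sum_i P(\Omega_i) .
\]
We say that $\Sigma_{ij}$ is \emph{missing} if $A_{ij} = 0$. The multi-bubble problem asks for the clusters attaining
\[
I(v) := \inf \{ P(\Omega) \; ; \; V(\Omega) = v \} .
\]
The case $q=5$ is the quadruple-bubble problem.

For $q \leq n+2$, Sullivan \cite[Problem 2]{SM} conjectured that the minimizers are the \emph{standard bubbles}: the M\"obius images and stereographic projections of the Voronoi partition of $\S^n$ defined by $q$ equidistant points. This work concerns $q = n+3$, when there are no such points. Our candidates are the following.

\begin{definition}[Prism Bubble] \label{def:prism}
Let $q = n+3$. Let $u_3,\ldots,u_q \in \R^n$ be the vertices of a centered regular simplex with unit edges, and set $\eta := \sqrt{1 - |u_3|^2}$. Given $s > 0$, consider the following $q$ functions of $p = (p',p_{n+1}) \in \S^n$:
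\[
\eta (s + \sqrt{1+s^2}\, p_{n+1}) ~,~ \eta (s - \sqrt{1+s^2} \, p_{n+1}) ~,~ \scalar{u_3,p'} ~, \ldots ,~ \scalar{u_q,p'} .
\]
Let $\Omega_i$ be the set where the $i$-th function is the smallest. A prism bubble on $\S^n$ is a M\"obius image of $\Omega$. A prism bubble on $\R^n$ is a stereographic projection of one on $\S^n$ from a point of $\Omega_q$. The cells $\Omega_1$ and $\Omega_2$ are called its caps.
\end{definition}

Thus one starts with a standard bubble having $n+1$ cells, all of which meet at two points, and inflates each of these points into a new cell. The cells are arranged like the facets of a prism over a simplex, and only $\Sigma_{12}$ is missing.

\subsection{Previously known and related results}

\begin{itemize}
\item $q \leq n+2$ -- Following the double-bubble theorem \cite{HMRR} and the triple-bubble theorems on $\R^2$ and $\S^2$ \cite{Wichiramala,Lawlor}, Milman and Neeman \cite{MN} proved that for $q \leq n+1$ a minimizer is a spherical Voronoi cluster with connected cells. They deduced Sullivan's conjecture for $q \leq \min(5,n+1)$, which includes the quadruple-bubble for $n \geq 4$, and later treated $q=6$ \cite{MN5}. In recent preprints, the conjecture was confirmed on both spaces for $q \leq n+1$ by Wang \cite{Wang1}, and for all $q \leq n+2$ in \cite{Wang2,LWXZ,Critical}. Lu, Wang, Wang, Xia and Zhang \cite{LG} extended the inequality to manifolds with a lower Ricci bound. In particular, the quadruple-bubble problem is solved for $n \geq 3$.
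\item $q > n+2$ -- Paolini, Tamagnini and Tortorelli \cite{PTa,PTo} determined the minimizer for four \emph{equal} areas in $\R^2$, and Hales \cite{Hales} for twelve equal areas in $\S^2$. Numerical candidates for other equal-area partitions of $\S^2$ appear in \cite{CF}.
\end{itemize}
We are not aware of any case with $q > n+2$ which has been solved for all volumes.

\subsection{Main results}

In the statements below, uniqueness is up to isometries, null sets and permutations of cells of equal volume.

\begin{theorem}[Quadruple Bubble Theorem on $\R^2$ and $\S^2$] \label{thm:main}
Let $M^2 \in \{\R^2,\S^2\}$, $q=5$, and let $v \in \interior \V$ with $v_1 \leq \ldots \leq v_5$. Then there is a unique prism bubble with volumes $v$, and it uniquely minimizes perimeter among all $5$-clusters with these volumes.
\end{theorem}

Note that the ordering makes the caps the two smallest cells. The theorem appears to be new on $\S^2$ even for five equal areas. Together with the results above, it extends the structure theorem of \cite{MN} to quadruple-bubbles in all dimensions.

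\begin{corollary}
For all $n \geq 2$, $q \leq 5$ and $v \in \interior \V$, the minimizing $q$-cluster on $\R^n$ or $\S^n$ is unique, spherical Voronoi, and has connected cells.
\end{corollary}

Half of the proof of Theorem \ref{thm:main} works in every dimension.

\begin{theorem}[Clusters with a Missing Interface] \label{thm:missing}
Let $n \geq 2$, $q = n+3$, and let $v \in \interior \V$ with $v_1 \leq \ldots \leq v_q$. Then there is a unique prism bubble on $M^n$ with volumes $v$. It uniquely minimizes perimeter among all $q$-clusters with these volumes for which at least one interface (no matter which) is missing.
\end{theorem}

\begin{remark}
One would like to remove the last assumption for all $n$. We are only able to do so when $n=2$. A spherical Voronoi $(n+3)$-cluster always has a missing interface, since otherwise its homogeneous parameters would span a positive-definite subspace of dimension $n+2$ in Minkowski space $\R^{n+1,1}$. So for $n \geq 3$, prism bubbles are the unique minimizers if and only if the spherical Voronoi structure of minimizers persists for $q=n+3$. We leave this question open.
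\end{remark}

\subsection{Method of proof and comparison with previous approaches}

The proof of Sullivan's conjecture in \cite{Wang2,LWXZ,LG} shows that the isoperimetric deficit is superharmonic along the M\"obius orbit of a cluster. This cannot be true when $q=n+3$: a M\"obius map may turn the caps of a minimizing prism bubble into large cells, after which it is no longer minimizing. We proceed in three steps.

\begin{enumerate}[(1)]
\item If $\Sigma_{ab}$ is missing, its surface tension may be raised at no cost. We raise it until the tensions are the distances between the vertices of a bipyramid in $\R^{n+1}$. In Section \ref{sec:weighted} we extend the Bochner argument of \cite{LG} from regular simplices with at most $n+2$ vertices to arbitrary polytopes. A reflection argument then selects the best pair $\{a,b\}$, and Theorem \ref{thm:missing} follows in Section \ref{sec:prism}.
\item When $n=2$, five connected cells cannot be pairwise adjacent, so it remains to deal with disconnected cells. In the spirit of Lawlor's unification \cite{Lawlor}, we work at a volume vector where the true profile lies furthest below the conjectured one. There, a component can be given to another cell without restoring the volumes. This is enough to show, in Section \ref{sec:connected}, that at most two cells are disconnected.
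\item In Section \ref{sec:final} we show that if, in addition, no interface is missing, then the cluster is obtained from a standard triple-bubble by inflating vertices at least twice. Such a cluster is too long.
\end{enumerate}
Contrary to \cite{MN}, no use is made of the second variation of a minimizing cluster.

\section{Preliminaries} \label{sec:prelim}

Throughout, $m := n-1$, and $a_{ij}$ stands for $a_i - a_j$ whenever the $a_i$ are defined.

\subsection{Minimizing clusters in dimension two} \label{subsec:planar}

We use the following standard facts, see \cite{Morgan} and \cite[Section 2 and Lemma 9.3]{MN}. For each $v \in \interior \V$ there is a minimizing cluster on $M^2$. Its cells may be taken open, and then the union $\Sigma$ of their boundaries is compact and connected. It consists of finitely many arcs (edges), which meet in threes at $120^\circ$ angles. There is a vector $\kappa \in \R^q$ so that each edge of $\Sigma_{ij}$ has curvature $\kappa_{ij}$ with respect to the normal pointing from $\Omega_i$ to $\Omega_j$. We call the connected components of the cells \emph{faces}.

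\subsection{M\"obius geometry} \label{subsec:Mobius}

We follow \cite[Section 10]{MN}. Let $\scalar{\cdot,\cdot}_1$ be the scalar product of $\R^{n+1,1}$, and set $\bar p := (p,1)$ for $p \in \S^n$. A non-zero vector $z = (\underline z,z_{n+2})$ with $z_{n+2} \geq |\underline z|$ defines the conformal metric
\[
g_z := \rho_z^2 \, g_{\S^n} ~,~ \rho_z(p) := -1/\scalar{z,\bar p}_1 ,
\]
of constant curvature $K(z) := -\scalar{z,z}_1$. Quantities computed in $g_z$ are denoted by $V^z, P^z, A^z_{ij}$. We identify $M^n$ with $(\S^n,g_{z_*})$, where $z_* = o := (0,1)$ if $M^n = \S^n$, and $z_* = \bar p_*$ if $M^n = \R^n$; here $p_*$ is the point at infinity.

On the hyperbolic space $\HH^{n+1} = \{ K(z) = 1 \}$ one has $\Delta_z \rho_z(p)^s = s(s-n) \rho_z(p)^s$. Hence, for every cluster on $\S^n$:
\begin{equation} \label{eq:harmonic}
\Delta V^z(\Omega_i) = 0 ~,~ (\Delta + m) A_{ij}^z = 0 .
\end{equation}
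The first function is a Poisson integral. Its radial limits are $V(\S^n) 1_{\Omega_i}$ almost everywhere, so it determines $\Omega_i$.

A geodesic sphere in $\S^n$ with unit normal $\n$ and curvature $k$ is represented by the unit spacelike vector $(\n - k p, -k)$. Its curvature in $g_z$ is the scalar product of this vector with $z$. At a common point of three spheres, the normals and the curvatures both sum to zero if and only if the three vectors do. Given $Y_1,\ldots,Y_q \in \R^{n+1,1}$, we write $Yz := (\scalar{Y_i,z}_1)_i \in \R^q$, and let $\Omega(Y)$ be the cluster whose $i$-th cell is the set where $\scalar{Y_i,\bar p}_1$ is the smallest. The standard bubbles on $\S^n$ are those $\Omega(Y)$ for which $\scalar{Y_{ij},Y_{ij}}_1 = 1$ for all $i \neq j$, and they are stationary.

\subsection{Marginals}

We will twice use the Borell--Brascamp--Lieb theorem \cite{Borell,BL} in the following form. Let $f$ be positive on a convex subset of $\R^a \times \R^b$ and zero elsewhere. If $f^{-1/s}$ is convex on that subset for some $s > b$, then $(\int_{\R^b} f(\cdot,y)\, dy)^{-1/(s-b)}$ is convex.

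\section{The model profile of a polytope} \label{sec:model}

Let $u = (u_1,\ldots,u_q)$ be the vertices of a convex polytope in $\R^d$, and let $Z$ be a standard Gaussian vector in $\R^d$. For $K \geq 0$, define a measure $\mu_K$ on $\R^d$ by:
\[
\int f \, d\mu_K := c_n \int_0^\infty \EE f(Z/t) \, t^{n-1} e^{-K t^2/2} \, dt ,
\]
where $c_n$ is chosen so that $\mu_1(\R^d) = V(\S^n)$. Its density is $\varrho_K(x) = c_{n,d} (K + |x|^2)^{-\frac{n+d}{2}}$. These measures are compatible with orthogonal projections. When $d=1$, the substitution $x = \cot r$ (or $x = 1/r$ if $K=0$) shows that $\mu_K[k,\infty)$ and $m \int_k^\infty x \, d\mu_K$ are the volume and perimeter of the ball in $M^n$ whose boundary has curvature $k$. We write $\beta$ for the isoperimetric profile of $M^n$.

For $\kappa \in \R^q$ set:
\begin{gather*}
\ell_i(x) := \scalar{u_i,x} - \kappa_i ~,~ D_i(\kappa) := \{ x \in \R^d \; ; \; \ell_i(x) > \ell_j(x) \;\; \forall j \neq i \} , \\
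\Phi_u(\kappa) := c_n \int_0^\infty \EE \max_i \, (\scalar{u_i,Z} - t \kappa_i) \; t^{n-2} e^{-K t^2/2} \, dt , \\
\I_u(v) := m \inf_{\kappa} \, ( \Phi_u(\kappa) + \scalar{\kappa,v} ) .
\end{gather*}
When $K=0$ we always normalize $u_q = 0$ and $\kappa_q = 0$, and omit the term $\kappa_q v_q$. In that case $\Phi_u(\kappa) < \infty$ exactly when $\kappa_i > 0$ for all $i<q$. In all cases $\Phi_u(\kappa) = \int \max_i \ell_i \, d\mu_K$, and $\Phi_u$ depends only on the distances $|u_{ij}|$.

\begin{lemma} \label{lem:basic}
\hfill
\begin{enumerate}[(i)]
\item $\I_u$ is non-negative, concave and continuous on $\V$. If $v_i = 0$, the point $u_i$ may be deleted without changing $\I_u(v)$.
\item \label{it:kappa} For $v \in \interior \V$, the infimum is attained at a point $\kappa = \kappa(v)$, unique up to adding a constant, which is characterized by $\mu_K(D_i(\kappa)) = v_i$ for all $i$. On $\interior \V$, $\I_u$ is $C^1$ and strictly concave, with gradient $m \kappa(v)$.
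\item \label{it:primal} With $D_i = D_i(\kappa(v))$, we have $\I_{u'}(v) \geq m \sum_i \int_{D_i} \scalar{u'_i,x} \, d\mu_K$ for every $u'$, with equality when $u' = u$.
\item \label{it:limit} If $K \downarrow 0$ and $(v_1,\ldots,v_{q-1})$ converges to a positive vector, then $\I_u(v)$ and $\kappa(v)$ (normalized by $\kappa_q=0$) converge to their Euclidean counterparts.
\end{enumerate}
\end{lemma}
\begin{proof}
$\Phi_u$ is convex with $\partial_i \Phi_u = -\mu_K(D_i)$. All of the $D_i$ are non-empty, so $\Phi_u$ is strictly convex modulo constants. For $v \in \interior \V$ the function to be minimized is coercive modulo constants. This gives (ii). For (iii), use $\max_j \ell_j \geq \ell_i$, with equality on $D_i$. As an infimum of affine functions, $\I_u$ is concave and upper semi-continuous, and hence continuous on the polyhedron $\V$. Letting $\kappa_i \rightarrow \infty$ deletes $u_i$. Finally, with $\kappa_q = 0$, the convex functions $\Phi_u$ increase as $K \downarrow 0$ and converge locally uniformly on the open orthant, which gives (iv).
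\end{proof}

Assume now that $K=1$ and that $u$ is a simplex, $d = q-1$. Modulo constants we may write $\kappa_i = \scalar{u_i,\xi}$, and we regard $\Phi = \Phi_u$ as a smooth function of $\xi \in \R^d$:
\[
\Phi(\xi) = \int \phi(x - \xi) \, d\mu_1(x) ~,~ \phi := \max_i \scalar{u_i,\cdot} ~,~ \nabla \Phi = -\sum_i \mu_1(D_i) u_i .
\]
We denote its derivatives by $\Phi_a, \Phi_{ab}, \ldots$, sum over repeated indices $a,b,c,e$, and set $G^{ab} := \delta^{ab} + \xi^a \xi^b$.

\begin{lemma}
With $v_i = \mu_1(D_i)$, we have:
\begin{align}
\Phi_{ab} G^{ab} & = m (\Phi - \Phi_a \xi^a) = \I_u(v) , \label{eq:PDE0} \\
\Phi_{abc} G^{bc} & = -(n+1) \Phi_{ab} \xi^b , \label{eq:PDE1} \\
\Phi_{abce} G^{ce} & = -(n+3) \Phi_{abc} \xi^c - (n+1) \Phi_{ab} . \label{eq:PDE2}
\end{align}
\end{lemma}
\begin{proof}
Let $\mathsf{D} := \xi^a \partial_a$ and $\chi(\xi) := \EE \phi(Z - \xi)$. Since $\phi$ is $1$-homogeneous, Gaussian integration by parts gives $\Delta \chi = (1 - \mathsf{D}) \chi$. As $\Phi(\xi) = c_n \int_0^\infty \chi(t \xi) t^{n-2} e^{-t^2/2} dt$, an integration by parts in $t$ gives $\Delta \Phi = (m + \mathsf{D})(1 - \mathsf{D}) \Phi$. This is (\ref{eq:PDE0}), and the other two identities are its derivatives.
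\end{proof}

The next lemma relates $\Phi_u$ to actual clusters. Its first part is essentially \cite[Lemma 2.4]{LG}.

\begin{lemma}[Standard Bubbles] \label{lem:standard}
Let $\Omega = \Omega(Y)$ be a standard bubble on $\S^n$ and let $u$ be a regular simplex with unit edges. Let $K = K(z) > 0$, $\kappa = Yz$, and $\E^z := P^z - m \scalar{\kappa,V^z}$. Then:
\begin{enumerate}[(i)]
\item $V^z(\Omega_i) = \mu_K(D_i(\kappa))$.
\item $\E^z(\Omega) = m \Phi_u(\kappa)$.
\item \label{it:increment} If $\Omega'$ is obtained by deleting $Y_i$, then $\E^z(\Omega) - \E^z(\Omega') = m \int (\ell_i - \max_{j \neq i} \ell_j)_+ \, d\mu_K$.
\end{enumerate}
For $z = \bar p_*$, (i) and (iii) remain valid if $p_* \notin \overline{\Omega_i}$, and (ii) if $p_* \in \Omega_q$. Here the difference in (iii) is computed inside $\overline{\Omega_i}$, outside of which the two clusters agree.
\end{lemma}
\begin{proof}
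By scaling assume $K=1$. After a translation and a Lorentz transformation, $Y_i = (u_i,0)$ with $u_i \in \R^d \subset \R^{n+1}$. Then $\xi(z)$ is the projection of $\underline z$ onto $\R^d$, and on $\HH^{n+1}$ we have $\Delta \xi = (n+1) \xi$ and $\scalar{\nabla \xi^a, \nabla \xi^b} = G^{ab}$. By (\ref{eq:PDE1}), $\nabla \Phi(\xi(z))$ is harmonic. So both sides of (i) are bounded harmonic functions, and they have the same radial limits almost everywhere. This proves (i).

The Hessian of $\I_u$ as a function of $\nabla \Phi$ is $-m (\nabla^2 \Phi)^{-1}$. Hence $\Delta \I_u(V^z) = -m \Phi_{ab} G^{ab} = -m \I_u(V^z)$, and $P^z - \I_u(V^z)$ is annihilated by $\Delta + m$. This function is also constant, because $dP^z = m \scalar{\kappa, dV^z}$ by stationarity. It therefore vanishes, which is (ii), and (iii) follows. The last assertion is obtained by dominated convergence, since $p_* \notin \overline{\Omega_i}$ means that $\kappa_i > \kappa_j$ for some $j$ when $z = \bar p_*$.
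\end{proof}

\section{An isoperimetric inequality for unequal tensions} \label{sec:weighted}

Define $P_u(\Omega) := \sum_{i<j} |u_{ij}| A_{ij}$. There is no restriction on $q$ or $d$ in this section.

\begin{theorem} \label{thm:weighted}
Every $q$-cluster $\Omega$ on $M^n$ satisfies $P_u(\Omega) \geq \I_u(V(\Omega))$. If equality holds, then $P^z_u(\Omega) = \I_u(V^z(\Omega))$ for all $z \in \HH^{n+1}$.
\end{theorem}

We follow the scheme of \cite{LG}. The use of rotations in the next lemma, and of a second radial solution in the Euclidean equality case, is taken from \cite{Wang2}. In the first two subsections, $K=1$ and $u$ is a simplex. We write $N := n+1$ and $F := \nabla^2 \Phi$.

\subsection{A fourth-order inequality}

\begin{lemma} \label{lem:quartic}
$F$ is positive-definite. If $B$ is a symmetric matrix and $h \in \R^d$ solves $\Phi_{ab} h^b = \Phi_{abc} B^{bc}$, then $\Phi_{abce} B^{ab} B^{ce} \leq (1 + \frac1N) F(h,h)$.
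\end{lemma}
\begin{proof}
Let $C_{ij}$ and $C_{ijl}$ be the convex cones, of dimensions $d-1$ and $d-2$, on which the indicated indices attain the maximum defining $\phi$. Differentiating $\phi$ twice, we find:
\[
F = \sum_{i<j} a_{ij} \, u_{ij} \otimes u_{ij} ~,~ a_{ij}(\xi) := \frac{1}{|u_{ij}|} \int_{C_{ij}} \varrho_1(x + \xi) \, d\H^{d-1}(x) > 0 .
\]
Since $\varrho_1^{-1/(n+d)}$ is convex, so is $a_{ij}^{-1/N}$, by Borell--Brascamp--Lieb. For a matrix $T$ set $J_{ij}(T) := \scalar{\nabla a_{ij}, T u_{ij}} = -J_{ji}(T)$. The derivatives of $\Phi$ are symmetric tensors. So whenever the symmetric part of $T$ is $B$, we have $\sum_{i<j} J_{ij}(T) u_{ij} = F h$ and:
\begin{equation} \label{eq:BBL}
\Phi_{abce} B^{ab} B^{ce} = \sum_{i<j} \nabla^2 a_{ij}(T u_{ij}, T u_{ij}) \leq \Big(1 + \frac1N \Big) \sum_{i<j} \frac{J_{ij}(T)^2}{a_{ij}} .
\end{equation}
It is enough to find a skew-symmetric $R$ with $J_{ij}(B+R) = a_{ij} \scalar{h,u_{ij}}$, for then the last sum equals $F(h,h)$.

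Now $J$ maps the skew-symmetric matrices into the space $\{ (J_{ij}) \; ; \; \sum_{i<j} J_{ij} u_{ij} = 0\}$, which contains $(a_{ij} \scalar{h,u_{ij}} - J_{ij}(B))$. Both spaces have dimension $\binom d2$, so we need only check injectivity. Put $\omega_{ij} := \scalar{R u_i,u_j}$. The vector $R u_{ij}$ is tangent to $C_{ij}$, and the divergence theorem on $C_{ij}$ gives:
\[
J_{ij}(R) = - \sum_{l \neq i,j} b_{ijl} (\omega_{ij} + \omega_{jl} + \omega_{li}) ~,~ b_{ijl} := \frac{1}{|u_{ij} \wedge u_{il}|} \int_{C_{ijl}} \varrho_1(x+\xi) \, d\H^{d-2}(x) .
\]
The weights $b_{ijl}$ are positive and symmetric, so
\[
\sum_{i<j} \omega_{ij} J_{ij}(R) = -\sum_{i<j<l} b_{ijl} (\omega_{ij} + \omega_{jl} + \omega_{li})^2 .
\]
Hence $J(R) = 0$ forces $\scalar{R u_{iq},u_{jq}} = 0$ for all $i,j$, that is, $R = 0$.
\end{proof}

\subsection{The Bochner argument}

\begin{proposition} \label{prop:Bochner}
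Let $\Omega$ be a cluster on $\S^n$ with $V(\Omega) \in \interior \V$. Then $L(z) := \I_u(V^z(\Omega))$ satisfies $(\Delta + m) L \geq 0$ on $\HH^{n+1}$.
\end{proposition}
\begin{proof}
Let $\xi(z)$ correspond to $\kappa(V^z(\Omega))$, and let $g$ be the hyperbolic metric. Set:
\[
\Gamma^{ab} := \scalar{\nabla \xi^a,\nabla \xi^b} ~,~ B := \Gamma - G ~,~ S^a := \nabla^2 \xi^a - \xi^a g ~,~ E^a := \operatorname{tr} S^a ~,~ f := \Phi_{ab} B^{ab} .
\]
By (\ref{eq:harmonic}) the map $\nabla \Phi(\xi)$ is harmonic. In view of (\ref{eq:PDE1}) and (\ref{eq:PDE0}), this gives:
\begin{equation} \label{eq:E}
\Phi_{ab} E^b + \Phi_{abc} B^{bc} = 0 ~,~ \Delta L = -m \Phi_{ab} \Gamma^{ab} = -m (f + L) .
\end{equation}
We must show that $f \leq 0$. We have $\nabla B^{ab} = S^a \nabla \xi^b + S^b \nabla \xi^a$, and $\dv S^a = \nabla E^a$ because $\mathrm{Ric} = -n g$. Writing $F(S,S) := \Phi_{ab} \scalar{S^a,S^b}$, it follows that:
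\begin{align*}
\Delta f = \; & B^{ab} (\Phi_{abce} \Gamma^{ce} + \Phi_{abc} \Delta \xi^c) + 2 F(S,S) + 2 F(E,\xi) \\
& + 2 \big[ \Phi_{abc} \scalar{\nabla B^{bc},\nabla \xi^a} + \Phi_{ab} \scalar{\nabla E^b,\nabla \xi^a} \big] .
\end{align*}
Differentiating the first equation in (\ref{eq:E}) along $\nabla \xi^a$ shows that the square bracket equals $-\Phi_{abce} B^{ab} \Gamma^{ce} - \Phi_{abc} E^a \Gamma^{bc}$. Moreover, by (\ref{eq:PDE1}), (\ref{eq:PDE2}) and (\ref{eq:E}):
\begin{align*}
\Phi_{abc} B^{ab} \Delta \xi^c & = \Phi_{abc} E^a \Gamma^{bc} = -F(E,E) - N F(E,\xi) , \\
\Phi_{abce} B^{ab} G^{ce} & = (N+2) F(E,\xi) - N f .
\end{align*}
The terms $F(E,\xi)$ cancel, and we obtain:
\[
\Delta f = N f + 2 F(S,S) + F(E,E) - \Phi_{abce} B^{ab} B^{ce} \geq N f ,
\]
by Lemma \ref{lem:quartic} with $h = -E$ and the inequality $F(S,S) \geq F(E,E)/N$.

Suppose that $f(z_0) > 0$. Then the spherical means of $f$ around $z_0$ are at least $f(z_0)$. By (\ref{eq:E}), the spherical means $\bar L$ of $L \geq 0$ satisfy $\Delta \bar L \leq -m f(z_0)$. They therefore tend to $-\infty$, a contradiction.
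\end{proof}

\subsection{Proof of Theorem \ref{thm:weighted}}

Discard the empty cells, regard $\Omega$ as a cluster on $\S^n$, and set $w(z) := P^z_u(\Omega) - \I_u(V^z(\Omega))$. Then
\begin{equation} \label{eq:super}
(\Delta + m) w \leq 0 \text{ on } \HH^{n+1}
\end{equation}
in the distributional sense. For a simplex this is Proposition \ref{prop:Bochner}. In general, approximate $u$ by the simplices $(u_i,\eps e_i)_i$ in $\R^d \times \R^q$, for which the profiles converge uniformly.

Let $r$ be the distance from $o$, and let a bar denote the mean over the sphere of radius $r$. The function $\psi(r) := \overline{\rho_z(p)^m}$ does not depend on $p$, and is a positive solution of $(\Delta + m) \psi = 0$. Since $2m \geq n$, the integral $\int_{\S^n} (1 - \scalar{\theta,p})^{-m} d\theta$ diverges, and so $e^{mr} \psi(r) \rightarrow \infty$ by Fatou's lemma.

By Lemma \ref{lem:basic} \ref{it:primal} and the single-bubble inequality, for each $j$:
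\[
\I_u(V^z(\Omega)) \leq \sum_i |u_{ij}| \, \beta(V^z(\Omega_i)) \leq \sum_i |u_{ij}| \, P^z(\Omega_i) .
\]
Choose $j$ in a pair $\{j,l\}$ for which $A^z_{jl}$ is largest. We find that $w(z) \geq -C \sum_{e \neq e'} \min(A_e^z,A_{e'}^z)$, where $e,e'$ range over the pairs. Given $\eps > 0$, choose disjoint compact subsets of the interfaces which carry all but $\eps$ of their area. The direction of $z$ is at a definite distance from at least one of any two of these sets, and on that set $\rho_z^m \leq C_\eps e^{-mr}$. Therefore
\[
\overline{\min(A_e^z,A_{e'}^z)} \leq 2 \eps \psi(r) + C_\eps e^{-mr} ,
\]
and hence $\liminf_{r \rightarrow \infty} \bar w / \psi \geq 0$. But $\bar w / \psi$ is non-increasing by (\ref{eq:super}), so $w(o) \geq 0$. This proves the inequality on $\S^n$, and hence $w \geq 0$ on all of $\HH^{n+1}$.

Extend $w$ to the interior of the light cone, where it is homogeneous of degree $-m$. If $M^n = \R^n$, then $w(z_* + \eps o) \rightarrow P_u(\Omega) - \I_u(V(\Omega))$ as $\eps \downarrow 0$, by monotone convergence and Lemma \ref{lem:basic} \ref{it:limit}. This proves the inequality on $\R^n$.

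Finally, suppose that $w \not\equiv 0$. Then $w > 0$ everywhere by the strong minimum principle. The function $\sinh^{-m} r$ is also annihilated by $\Delta + m$, and it is $o(\psi)$. Choose $c > 0$ so that $w \geq c \sinh^{-m} r$ when $r=1$. The minimum principle for $(w - c \sinh^{-m} r)/\psi$ extends this to $r \geq 1$. In homogeneous terms $w(z) \geq c |\underline z|^{-m}$ there, so $w(z_* + \eps o) \geq c$ for small $\eps$ when $M^n = \R^n$. Thus the inequality is strict on both spaces. \qed

\section{Prism bubbles minimize when an interface is missing} \label{sec:prism}

Let $q = n+3$. Denote by $u^{ab}$ the bipyramid in $\R^{n+1}$ formed by two regular unit simplices with a common facet, and with apexes $u_a,u_b$. Then $|u_{ij}| = 1$ for all $\{i,j\} \neq \{a,b\}$, and since $n \geq 2$ each such pair spans an edge of the bipyramid. In the notation of Definition \ref{def:prism}, $u^{12}$ consists of $(0,\eta)$, $(0,-\eta)$ and $(u_3,0),\ldots,(u_q,0)$. From now on we write $\Phi^{ab}$ and $\I^{ab}$ for the associated functions, and set:
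\[
\I := \min_{a<b} \I^{ab} .
\]
This function is continuous on $\V$, strictly concave on $\interior \V$, and symmetric in the finite volumes. If $\Sigma_{ab}$ is missing, Theorem \ref{thm:weighted} gives:
\begin{equation} \label{eq:missing}
P(\Omega) = P_{u^{ab}}(\Omega) \geq \I^{ab}(V(\Omega)) \geq \I(V(\Omega)) .
\end{equation}

\subsection{Selecting the caps}

\begin{lemma} \label{lem:caps}
Let $v \in \interior \V$, suppose that $\I^{ab}(v) = \I(v)$, and let $\kappa = \kappa(v)$ be the minimizer for $u^{ab}$. Then $v_a,v_b \leq v_c$ and $\kappa_a,\kappa_b \geq \kappa_c$ for all $c \neq a,b$. Moreover:
\begin{equation} \label{eq:gap}
\frac{\kappa_a + \kappa_b}{2} > \bar \kappa := \frac{1}{n+1} \sum_{c \neq a,b} \kappa_c .
\end{equation}
\end{lemma}
\begin{proof}
Let $R$ be the reflection exchanging $u_a$ and $u_c$. After a translation it is linear. It fixes the other vertices except for $u_b$, and replacing $u_b$ by $R u_b$ turns $u^{ab}$ into $u^{cb}$.

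Suppose that $\kappa_a < \kappa_c$, and let $H := \max_{i \neq b} \ell_i$. On the half-space $\{ \scalar{u_{ca},x} > 0\}$ we have $H(x) \leq H(Rx)$. As $u_b$ is closer to $u_c$ than to $u_a$, we also have $\ell_b(x) > \ell_b(Rx)$ there. Consequently:
\begin{align*}
& \max(H(x),\ell_b(x)) + \max(H(Rx),\ell_b(Rx)) \\
& \qquad \geq \max(H(x),\ell_b(Rx)) + \max(H(Rx),\ell_b(x)) .
\end{align*}
This is strict where $\ell_b$ slightly exceeds $\ell_c$ and both are much larger than the remaining $\ell_i$. Such points exist since $\{b,c\}$ spans an edge. Taking $x = Z/t$ and integrating, we get $\Phi^{cb}(\kappa) < \Phi^{ab}(\kappa)$. So $\I^{cb}(v) < \I(v)$, which is absurd. Hence $\kappa_a \geq \kappa_c$, and in particular $a \neq q$ on $\R^n$.

To see that $v_a \leq v_c$, we may assume $v_c < \infty$. Testing $\I^{cb}(v)$ with the vector obtained by swapping $\kappa_a$ and $\kappa_c$ gives $\I^{cb}(v) \leq \I^{ab}(v) - m \kappa_{ac} v_{ac}$. This settles the case $\kappa_a > \kappa_c$. If $\kappa_a = \kappa_c$, then $\kappa$ is also the minimizer for $u^{cb}$, and $v_a = v_c$ by Lemma \ref{lem:basic} \ref{it:kappa}. The same applies to $b$.

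If (\ref{eq:gap}) fails, all of the $\kappa_i$ are equal. This is impossible on $\R^n$. On $\S^n$, it makes $D_a$ the normal cone of a vertex of a regular simplex, so $v_a = V(\S^n)/(n+2)$, and likewise for $v_b$. As the other $n+1$ volumes are at least as large, this is impossible too.
\end{proof}

\subsection{Prism bubbles of prescribed curvature}

Write $\R^{n+1,1} = \R^n \times \R^{1,1}$, and consider the parameters:
\begin{equation} \label{eq:Y}
Y_1 = \eta \Big(0, \sqrt{1+s_1^2}, -s_1\Big) ~,~ Y_2 = \eta \Big(0,-\sqrt{1+s_2^2}, -s_2\Big) ~,~ Y_i = (u_i,0,0) \;\; (i \geq 3) .
\end{equation}
If $s_1 + s_2 > 0$, a boost of $\R^{1,1}$ makes $s_1 = s_2 > 0$. So the prism bubbles are the clusters $\Omega(Y)$ with $s_1 + s_2 > 0$, equipped with a metric $g_z$.

\begin{lemma} \label{lem:prism}
Let $\kappa$ satisfy (\ref{eq:gap}) for $\{a,b\} = \{1,2\}$, and on $\R^n$ also $\kappa_i > \kappa_q = 0$ for $i<q$. Then there is a prism bubble $\Omega$ on $M^n$ with curvatures $\kappa_{ij}$, unique up to isometry, and all prism bubbles arise in this way. It satisfies $V(\Omega_i) = \mu_K(D_i(\kappa))$ and $P(\Omega) = \I^{12}(V(\Omega))$.
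\end{lemma}
\begin{proof}
We look for $z = (\xi,\zeta) \in \R^n \times \R^{1,1}$ with $K(z) = K$ and $\scalar{Y_i,z}_1 = \kappa_i - \bar \kappa$. The equations for $i \geq 3$ determine $\xi$, and $\tau := \sqrt{K + |\xi|^2}$ is positive. After a boost, $\zeta = (0,\tau)$. The remaining equations read $\eta \tau s_i = \kappa_i - \bar \kappa$ for $i = 1,2$, and $s_1 + s_2 > 0$ is equivalent to (\ref{eq:gap}). On $\R^n$, the other condition on $\kappa$ says that the point at infinity lies in $\Omega_q$. This proves the first assertion.

Consider the three standard bubbles obtained by deleting $Y_2$, $Y_1$, or both. Since $\min_{i \geq 3} \scalar{u_i,p'} \leq 0$, cell $1$ of the first and cell $2$ of the second lie in the disjoint closed caps $\{ \scalar{Y_1,\bar p}_1 \leq 0 \}$ and $\{ \scalar{Y_2,\bar p}_1 \leq 0 \}$. Hence the volumes and the perimeter of $\Omega$ are those of the first, plus those of the second, minus those of the third. The same inclusion--exclusion holds for $\mu_K(D_i)$ and for $\Phi^{12}$, because $\ell_1 + \ell_2 < -2 \bar \kappa \leq 2 \max_{i \geq 3} \ell_i$. Lemma \ref{lem:standard} concludes the proof.
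\end{proof}

\subsection{Proof of Theorem \ref{thm:missing}}

By Lemma \ref{lem:caps}, $\I(v) = \I^{12}(v)$ and $\kappa := \kappa(v)$ satisfies (\ref{eq:gap}). By Lemmas \ref{lem:prism} and \ref{lem:basic} \ref{it:kappa}, there is a unique prism bubble with volumes $v$, and its perimeter is $\I(v)$. It is minimizing in the stated class by (\ref{eq:missing}).

Now let $\Omega$ attain equality in (\ref{eq:missing}). By Lemma \ref{lem:caps}, after permuting cells of equal volume we may assume that $\{a,b\} = \{1,2\}$. Write $u = u^{12}$.

\emph{No other interface is missing.} The field $-x \varrho_K(x)$ is the gradient of a positive multiple of $(K+|x|^2)^{1-\frac{n+d}{2}}$. So by the divergence theorem, Lemma \ref{lem:basic} \ref{it:primal} and Theorem \ref{thm:weighted}:
\[
\sum_{i<j} |u'_{ij}| A_{ij} \geq \I_{u'}(v) \geq \sum_{i<j} \alpha_{ij} \scalar{u_{ij},u'_{ij}}
\]
for all $u'$ near $u$, with equality at $u'=u$. Here $\alpha_{ij}$ is the integral of a positive function over the common facet of $D_i$ and $D_j$. Thus $\alpha_{12} = 0$ by (\ref{eq:gap}), while the other $\alpha_{ij}$, which correspond to edges of the bipyramid, are positive. The lengths of these edges can be varied independently. Differentiating, we get $A_{ij} = \alpha_{ij} > 0$ for all $\{i,j\} \neq \{1,2\}$.

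\emph{The multipliers are linear.} For $z \in \HH^{n+1}$ let $\kappa^z := \kappa(V^z(\Omega))$. By Theorem \ref{thm:weighted}, $\Omega$ minimizes $P_u^z - \I_u(V^z)$ for each $z$. Hence, for every smooth vector-field $X$ on $\S^n$:
\[
\sum_{i<j} \int_{\Sigma_{ij}} \rho_z^m \big( \dv_\Sigma X + m \nabla_X \log \rho_z \big) \, d\H^{n-1} = m \sum_{i<j} \kappa^z_{ij} \int_{\Sigma_{ij}} \rho_z^n \scalar{X,\n_{ij}} \, d\H^{n-1} ,
\]
where everything is computed in the round metric. Subtract the same identity for the point $o$ and the field $\rho_z^m X$. As $X$ is arbitrary, we find that for almost every $p \in \Sigma_{ij}$:
\[
\kappa^z_{ij} = \kappa^o_{ij}/\rho_z - \nabla_{\n_{ij}} (1/\rho_z) = \scalar{ (\n_{ij} - \kappa^o_{ij} p, -\kappa^o_{ij}) , z}_1 .
\]
By continuity in $z$, the exceptional set may be taken independent of $z$. Hence $\kappa^z = Yz$ modulo constants, where $\scalar{Y_{ij},Y_{ij}}_1 = 1$ for all $\{i,j\} \neq \{1,2\}$.

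\emph{Identifying $\Omega$.} After a translation and a Lorentz transformation, $Y$ has the form (\ref{eq:Y}), except that the two square roots might carry the same sign. In that case $Y_{12}$ would be timelike or zero, so that, say, $\kappa_1^z \geq \kappa_2^z$ for all $z$. The reflection exchanging $u_1$ and $u_2$ would then map $D_1(\kappa^z)$ into $D_2(\kappa^z)$, giving $V^z(\Omega_1) \leq V^z(\Omega_2)$ for all $z$. This is impossible, as one sees by taking radial limits at points of $\Omega_1$. So (\ref{eq:Y}) holds. We have $Y z_* = \kappa$ modulo constants (on $\R^n$, by Lemma \ref{lem:basic} \ref{it:limit}), and so $s_1 + s_2 > 0$ by (\ref{eq:gap}). Finally, Lemma \ref{lem:prism} gives $V^z(\Omega(Y)_i) = \mu_1(D_i(Yz)) = V^z(\Omega_i)$ for all $z \in \HH^{n+1}$. Therefore $\Omega = \Omega(Y)$ is a prism bubble. \qed

\section{At most two cells are disconnected} \label{sec:connected}

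From now on $n=2$, $m=1$ and $q=5$, and $\beta(s) = \sqrt{s (4 \pi - K s)}$. We already know that $I \leq \I$ on $\interior \V$.

\subsection{Estimates for the profile}

Set $\gamma_1 := 1$ and:
\[
\gamma_2 := \Big(\frac23 - \frac{\sqrt3}{2\pi}\Big)^{1/2} = 0.6253\ldots ~,~ \gamma_3 := \Big(\frac12 - \frac{\sqrt3}{2\pi}\Big)^{1/2} = 0.4736\ldots
\]
Then $\pi \gamma_r^2$ is the area of the planar disc, lens and Reuleaux triangle ($r=1,2,3$) with sides of curvature $1$ and corners of $120^\circ$.

\begin{lemma} \label{lem:pressure}
Let $v \in \interior \V$ and let $\kappa = \kappa(v)$ be the minimizer for a polytope $u$. Suppose that $u_i,u_{j_1},\ldots,u_{j_r}$ are at mutual distance $1$, where $r \leq 3$ and $v_i < \infty$. If $r > 1$, assume that $K v_i \leq 2 \pi$. Then:
\[
\delta := \frac1r \sum_{l=1}^r \kappa_{i j_l} \leq \gamma_r \, \beta'(v_i) .
\]
\end{lemma}
\begin{proof}
The half-space $\{x_1 \geq \beta'(s)\}$ has $\mu_K$-measure $s$. Setting $\nu_l := u_{i j_l}$, we have $D_i \subset \bigcap_l \{ \scalar{\nu_l,x} \geq \kappa_{i j_l} \}$, which settles the case $r=1$.

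For $r>1$ we may assume that $\delta > 0$, and after projecting, that we are in $\R^3$. By Borell--Brascamp--Lieb (and monotone convergence if $K=0$), the measure of the above intersection is a quasi-concave function of the $r$ thresholds. It is also symmetric in them. Hence $v_i \leq \mu_K(Q)$, where $Q := \bigcap_l \{ \scalar{\nu_l,x} \geq \delta \}$. It remains to show that $\mu_K(Q) \leq \mu_K(Q')$ for $Q' := \{ x_1 \geq \delta/\gamma_r \}$. When $K=0$, both sides equal $\pi \gamma_r^2/\delta^2$, by Lemma \ref{lem:standard} applied to a lens on a line or to a Reuleaux triangle on three rays.

Let $a(\tau)$ and $\tilde a(\tau) = 2\pi(1 - \tau/\gamma_r)_+$ be the solid angles of $Q$ and $Q'$ on the sphere of radius $\delta/\tau$. Each $\nu_l$ attains $\min_l \scalar{\nu_l,\cdot}$ on at most half of every circle of $\S^2$ centered at $\nu_l$. So $a$ is $r \pi$-Lipschitz, by Archimedes' theorem. As $r \pi < 2 \pi/\gamma_r$, the function $a - \tilde a$ increases on $[0,\gamma_r]$, and it is non-negative afterwards. Thus $Q$ is the larger set up to some radius, and the smaller one beyond it. Since $\varrho_1/\varrho_0$ increases with the radius, $\mu_0(Q) = \mu_0(Q')$ implies $\mu_1(Q) \leq \mu_1(Q')$.
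\end{proof}

\begin{lemma} \label{lem:transfer}
Let $v \in \interior \V$ and $0 < x < v_i < \infty$. Then for all $j \neq i$:
\[
\I(v) - \I(v - x e_i + x e_j) \leq \beta(v_i) - \beta(v_i - x) .
\]
\end{lemma}
\begin{proof}
At any point $v'$ of the segment, the vector $\kappa$ of Lemma \ref{lem:caps} is a supergradient of $\I$. So it is enough to check that $\kappa_{ij} \leq \beta'(v'_i)$. If $\{i,j\}$ is not the pair of apexes, this is Lemma \ref{lem:pressure}. Otherwise, $\kappa_{ij} \leq \kappa_{ic} \leq \beta'(v'_i)$ for any third index $c$.
\end{proof}

\begin{lemma} \label{lem:upper}
Let $v \in \interior \V$ with $v_1 \leq \ldots \leq v_5$ and $v_3 \leq 2 v_1$. Set $s := v_1 + v_2 + v_3$. Then:
\[
2 \I(v) < \frac{23}{17} \sum_{i=1}^3 \beta(v_i) + \beta(v_4) + \beta(v_4 + s) .
\]
\end{lemma}
\begin{proof}
Fix $u = u^{12}$ and put $t := (v_1+v_2)/3$. Decrease $v_1$ and then $v_2$ to zero, sharing the mass equally among the last three coordinates. Next decrease $v_3 + t$ to zero, sharing it equally between the last two. On $\S^2$, each of these three masses is at most $4\pi/3$. Integrating Lemma \ref{lem:pressure} along this path:
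\begin{equation} \label{eq:upper1}
\I(v) \leq \gamma_3 (\beta(v_1) + \beta(v_2)) + \gamma_2 \beta(v_3 + t) + \beta(v_4 + s/2) .
\end{equation}
We claim that:
\begin{equation} \label{eq:upper2}
2 \beta(v_4 + s/2) - \beta(v_4) - \beta(v_4+s) \leq \tfrac12 \beta(s/3) .
\end{equation}
The left-hand side is an integral of $|\beta''| = 4\pi^2/\beta^3$ against a weight symmetric about $v_4 + s/2$. On $\R^2$, $|\beta''|$ is decreasing. On $\S^2$, it is convex and symmetric about $2\pi$, and $v_4 + s/2 \leq 2 \pi$. In both cases the left-hand side does not decrease when $v_4$ is lowered to $s/3$. With $y := K s/(12\pi) \in [0,1/5]$, the claim then reads
\[
\sqrt{10 - 25 y} \leq \tfrac32 \sqrt{1-y} + 2 \sqrt{1-4y} ,
\]
or equivalently $5 - 9y \leq 8 \sqrt{(1-y)(1-4y)}$. This holds at $y = 0$ and $y = 1/5$, and the right-hand side is concave, so (\ref{eq:upper2}) follows.

We have $2 \gamma_2 < 1.251$, $2 \gamma_3 < 0.948$ and $23/17 > 1.352$. By (\ref{eq:upper1}) and (\ref{eq:upper2}), it suffices to show:
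\[
1.251 \, \beta(t + v_3) + 0.5 \, \beta(t + v_3/3) < 1.352 \, \beta(v_3) + 0.404 \, (\beta(v_1) + \beta(v_2)) .
\]
By concavity the left-hand side is at most $1.751 \, \beta(t + \alpha v_3)$, for some $\alpha \in (2/3,0.81)$. Note that $t + \alpha v_3 \geq v_3$ since $t \geq v_3/3$, and that $\beta(x)/\sqrt{x}$ is non-increasing. Setting $\sigma_i := \sqrt{v_i/v_3} \in [1/\sqrt2,1]$, we are reduced to:
\[
1.751 \sqrt{0.81 + (\sigma_1^2 + \sigma_2^2)/3} < 1.352 + 0.404 \, (\sigma_1 + \sigma_2) .
\]
By convexity it is enough to check the corners of the square. When none, one or both of the $\sigma_i$ equal $1$, the left-hand side is below $1.88$, $2.01$, $2.13$, and the right-hand side is above $1.92$, $2.04$, $2.15$, respectively.
\end{proof}

\subsection{Contact points}

\begin{definition}
We call $v \in \interior \V$ a contact point if for some $\theta \in (0,1]$:
\begin{equation} \label{eq:contact}
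I(v) - I(v') \leq \theta \, (\I(v) - \I(v')) \;\;\; \forall v' \in \interior \V .
\end{equation}
\end{definition}

\begin{lemma} \label{lem:contact}
If $I \neq \I$ on $\interior \V$, then there is a contact point $v$ with $I(v) < \I(v)$.
\end{lemma}
\begin{proof}
On $\V \setminus \interior \V$ some cell is empty, so $I \geq \I$ there by (\ref{eq:missing}). The function $I$ is lower semi-continuous. On $\S^2$ this follows by compactness. On $\R^2$, a cluster with areas close to $v$ can be corrected at small cost, by deleting the cells with $v_i = 0$, scaling down slightly and adding small discs.

On $\S^2$, take a minimum point of $I - \I$, with $\theta = 1$. On $\R^2$, both functions are positive and homogeneous of degree $1/2$. Take a minimum point of $I/\I$, with $\theta$ the minimal value.
\end{proof}

\begin{proposition} \label{prop:three}
Let $\Omega$ be a minimizing cluster whose volume vector $v$ is a contact point. Then at least three of its cells are connected. On $\R^2$, the unbounded cell is connected.
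\end{proposition}
\begin{proof}
Let $C \subsetneq \Omega_i$ be a union of faces, of finite area $x>0$. Giving $C$ to $\Omega_j$ and applying (\ref{eq:contact}), we obtain:
\begin{equation} \label{eq:relabel}
0 \leq \H^1(\partial C \cap \Sigma_{ij}) \leq \theta \, (\I(v) - \I(v - x e_i + x e_j)) \;\;\; \forall j \neq i .
\end{equation}
On $\R^2$, $\I$ is strictly increasing in each finite volume, so (\ref{eq:relabel}) is impossible for $i=5$. Thus the unbounded cell is connected.

Suppose that $\Omega_i$ is disconnected. Divide its faces into two groups, of areas $0 < x \leq y$. If $v_j < y$ for some $j$, then $v - x e_i + x e_j$ lies strictly between $v$ and the vector obtained by swapping $v_i$ and $v_j$. By symmetry and strict concavity of $\I$, this contradicts (\ref{eq:relabel}). Therefore:
\begin{equation} \label{eq:comparable}
v_i \leq 2 \min_j v_j .
\end{equation}
Next, set $X := \beta(x)/\beta(v_i)$ and $Y := \beta(y)/\beta(v_i)$. Since $\beta^2$ is subadditive, $X^2 + Y^2 \geq 1$. Sum (\ref{eq:relabel}) over $j$, and apply Lemma \ref{lem:transfer} and the single-bubble inequality. For the two groups this yields:
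\[
X \leq 4 (1-Y) ~,~ Y \leq 4(1-X) .
\]
It follows that $0 < 1 - Y^2 \leq 16 (1-Y)^2$, so $Y \leq 15/17$, and likewise for $X$. Thus $X,Y \in [8/17,15/17]$. On this interval $\frac{23}{17} X \geq X^2 + \frac{120}{289}$, and so $X + Y \geq 23/17$. We conclude that:
\begin{equation} \label{eq:split}
P(\Omega_i) \geq \beta(x) + \beta(y) \geq \tfrac{23}{17} \beta(v_i) .
\end{equation}

Now order the volumes increasingly, and suppose that three cells are disconnected. Then $v_3 \leq 2 v_1$ by (\ref{eq:comparable}). The numbers $\beta(v_i)$ are ordered in the same way as the $v_i$ (on $\S^2$, because $v_i + v_j \leq 4\pi$). Apply (\ref{eq:split}) to the three disconnected cells, and the single-bubble inequality to the other two. With $s = v_1+v_2+v_3$, we get:
\[
2 P(\Omega) = \sum_{i=1}^5 P(\Omega_i) \geq \frac{23}{17} \sum_{i=1}^3 \beta(v_i) + \beta(v_4) + \beta(v_4+s) > 2 \I(v)
\]
by Lemma \ref{lem:upper}. This contradicts $I(v) \leq \I(v)$.
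\end{proof}

\section{Prism bubbles are uniquely minimizing on $\R^2$ and $\S^2$} \label{sec:final}

By a \emph{stationary network} with multiplier $\kappa$ we mean a cluster on $M^2$, not necessarily minimizing, with the structure described in Subsection \ref{subsec:planar}. On $\R^2$ we normalize $\kappa_5 = 0$. Set $\E(\Omega) := P(\Omega) - \scalar{\kappa,V(\Omega)}$.

\subsection{Sliding and deflating}

The first lemma is well known, cf.~\cite{CHH,Wichiramala}. The second is the decoration theorem for foams \cite{WH}, supplemented by a formula for $\E$. We include proofs which cover both spaces.

\begin{lemma} \label{lem:simple}
Two faces of a minimizing cluster on $M^2$ share at most one edge.
\end{lemma}
\begin{proof}
Suppose that they share edges $e$ and $e'$. There is a Jordan curve running through the two faces which crosses $\Sigma$ only once on $e$ and once on $e'$. Let $\Sigma'$ be the part of $\Sigma$, other than these two edges, on a bounded side of the curve. At each vertex, the vectors in $\R^{3,1}$ representing the three circles sum to zero. Adding these relations over the vertices of $\Sigma'$ shows that $e$ and $e'$ lie on the same oriented circle (or line) $S$.

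Move $\Sigma'$ by the isometries which slide $S$ along itself, shortening $e$ and extending $e'$. This preserves the total length. It also preserves all areas, as a Killing field tangent to $S$ has no flux through a curve with endpoints on $S$. Continue until two distinct points of the network first meet; this happens no later than when $e$ collapses. The limiting cluster is minimizing, so no length is lost in the limit. Its boundary then has a point of density at least $2$, contradicting regularity.
\end{proof}

\begin{lemma} \label{lem:deflate}
Let $T$ be a bounded face of a stationary network $\Omega$ which has three edges, with $T \subset \Omega_i$ and neighbors in $\Omega_{j_1},\Omega_{j_2},\Omega_{j_3}$. Then $T$ is a cell of a M\"obius image of a standard triple-bubble, whose circles contain the three edges emanating from $T$. Erasing $\partial T$ and prolonging these edges into $T$ yields a stationary network $\Omega'$ with the same multiplier. If $u_i,u_{j_1},u_{j_2},u_{j_3}$ are at mutual distance $1$, then:
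\[
\E(\Omega) - \E(\Omega') = \int \big(\ell_i - \max(\ell_{j_1},\ell_{j_2},\ell_{j_3})\big)_+ \, d\mu_K > 0 .
\]
\end{lemma}
\begin{proof}
Apply an orientation-preserving M\"obius map taking the vertices of $T$, in order, to those of a planar Reuleaux triangle $T_0$. A circular arc with given endpoints is determined by its initial direction, and rotating this direction by $\vartheta$ rotates the final one by $-\vartheta$. Let $\vartheta_1,\vartheta_2,\vartheta_3$ be the rotations taking the sides of $T_0$ to those of $T$. Both triangles have $120^\circ$ corners, so $\vartheta_l + \vartheta_{l+1} \equiv 0 \pmod{2\pi}$. Hence the $\vartheta_l$ are all $0$ or all $\pi$. In the second case the sides of $T$ would be the arcs complementary to those of $T_0$, which cross each other. So $T = T_0$.

At each vertex the third circle is determined by the other two. So the emanating edges lie on the axes of $T_0$, which meet at its center at $120^\circ$ angles. Together with the three outward rays, $T_0$ forms a M\"obius image of a standard triple-bubble. The formula is Lemma \ref{lem:standard} \ref{it:increment}.
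\end{proof}

\subsection{Some interface is missing}

\begin{proposition} \label{prop:missing}
A minimizing $5$-cluster $\Omega$ on $M^2$ whose volume vector $v$ is a contact point has a missing interface.
\end{proposition}
\begin{proof}
Suppose not. By Lemma \ref{lem:simple}, the graph dual to $\Sigma$ is a simple triangulation of the sphere. Its nodes are the faces of $\Omega$. Label each node by its cell, so that adjacent nodes have different labels. By Proposition \ref{prop:three}, three labels $a,b,c$ are used exactly once, and on $\R^2$ we may take the unbounded cell to be one of them. Call the other two labels $d$ and $e$. The nodes $a,b,c$ are pairwise adjacent, and the cycle through them bounds two discs.

We claim that if such a disc has interior nodes, then one of them has degree $3$. This is clear if there is only one. Every triangle contains $a$, $b$ or $c$, since its labels are distinct. So there is no cycle of interior nodes, and these nodes span a forest. If there are at least two of them, then two have at most one interior neighbor. By planarity, at most one interior node is adjacent to all of $a,b,c$. This proves the claim.

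Deleting a node of degree $3$ gives a triangulation of the same kind. By Lemma \ref{lem:deflate}, it is dual to a stationary network with strictly smaller $\E$. Since $\Sigma_{de}$ is not missing, one of the discs has at least two interior nodes. Delete nodes until this disc has exactly two and the other has none, and call the resulting network $\Omega'$. At least one deletion takes place, because the complete graph on five nodes is not planar. So $\E(\Omega) > \E(\Omega')$.

The two remaining interior nodes are adjacent, as otherwise both would be adjacent to all of $a,b,c$. They therefore carry the labels $d$ and $e$. One of them, say $e$, has degree $3$. Its neighbors are $S \setminus \{f\}$ for some $f \in S := \{a,b,c,d\}$. Deleting it leaves a network $\Omega''$ with four triangular faces. By the first assertion of Lemma \ref{lem:deflate}, $\Omega''$ is a standard triple-bubble. Now take $u = u^{ef}$. Lemmas \ref{lem:standard} and \ref{lem:deflate} give:
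\[
\E(\Omega') = \int \Big( \max_{i \in S} \ell_i + \big(\ell_e - \max_{i \in S \setminus \{f\}} \ell_i\big)_+ \Big) \, d\mu_K \geq \int \max_{1 \leq i \leq 5} \ell_i \, d\mu_K = \Phi^{ef}(\kappa) .
\]
Consequently:
\[
I(v) = \E(\Omega) + \scalar{\kappa,v} > \Phi^{ef}(\kappa) + \scalar{\kappa,v} \geq \I(v) ,
\]
which contradicts $I \leq \I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:missing} and (\ref{eq:missing}), $I(v) \geq \I(v)$ at every contact point. Lemma \ref{lem:contact} then shows that $I = \I$ on $\interior \V$. But now every $v \in \interior \V$ is a contact point, with $\theta = 1$. So every minimizing cluster has a missing interface, and Theorem \ref{thm:missing} identifies it as the prism bubble.
\end{proof}

\end{document}
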